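\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\renewcommand{\P}{\operatorname{\mathbb{P}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fro}[1]{\|#1\|_F}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\trace}{\operatorname{trace}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\title{Oracle bounds with constant one for low-rank matrix recovery\\
from one random measurement per degree of freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $p\times n$ matrix of rank $r$ has $d_r=r(n+p-r)$ degrees of freedom. Cand\`es and Plan showed that nuclear-norm minimization recovers it from a constant times $d_r$ Gaussian measurements, with an error within a constant of an oracle error. We give a polynomial-time estimator for which both constants are $1+\epsilon$, for any fixed $\epsilon>0$ and large $\max(p,n)$. Neither constant can be less than one. The result holds for every rank, aspect ratio and spectrum, and it covers full-rank matrices. The estimator is told neither the rank nor the noise level. Along the way we show that the minimax risk of denoising a rank-$r$ matrix in unit Gaussian noise is $(1+o(1))d_r$, which settles a question of Donoho and Gavish.
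\end{abstract}

\section{Introduction}

In low-rank matrix recovery one wishes to estimate $M\in\R^{p\times n}$, $p\le n$, from $m$ noisy linear measurements
\[
y=\cA(M)+z .
\]
The matrices of rank $r$ form a manifold of dimension $d_r=r(n+p-r)$. If $\cA$ is generic and $m<d_r$, the implicit function theorem gives a continuum of rank-$r$ matrices with the same measurements as $M$. So $d_r$ measurements are necessary, even without noise.

Cand\`es and Plan \cite{CP} proved that for Gaussian measurements this count is correct up to a constant. Their most general error bound \cite[Theorem 2.7]{CP} reads as follows. If $\bar r\le c_1m/n$ and $m\le c_0n^2/\log(m/n)$, then for each fixed $M$ the matrix Dantzig selector and the matrix Lasso obey
\begin{equation}\label{eq:CP}
\fro{\hat M-M}^2\le C\Bigl(\sum_{i\le\bar r}\min(\sigma_i^2(M),n\sigma^2)+\sum_{i>\bar r}\sigma_i^2(M)\Bigr)
\end{equation}
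with high probability, where $\sigma$ is the noise level. One constant factor is lost here in the number of measurements, and another in the error.

This paper removes both losses. We construct a polynomial-time estimator which, up to a numerical tolerance chosen by the user, obeys
\begin{equation}\label{eq:intro}
\fro{\hat M-M}^2\le(1+\epsilon)\min_{r:\ d_r\le(1-\epsilon)m}\ \frac{\sum_{i>r}\sigma_i^2(M)+d_r\sigma^2}{1-d_r/m}
\end{equation}
with high probability. The fraction is, to leading order, the risk of least squares when an oracle reveals the tangent space to the rank-$r$ manifold at the best rank-$r$ approximation of $M$.

\subsection{A few special cases}
\begin{itemize}
\item \textbf{Low rank, no noise.} Any fixed matrix of rank $r$ is recovered to polynomially many bits from $d_r/(1-\epsilon)$ measurements. For square matrices of small rank this is about $2nr$, whereas nuclear-norm minimization needs about $6nr$.
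\item \textbf{Low rank with noise.} The squared error is at most $(1+\epsilon)d_r\sigma^2/(1-d_r/m)$. In the worst case no estimator can replace $1+\epsilon$ by $1-\epsilon$, whatever its running time.
\item \textbf{Full rank, no noise.} The squared error is within a factor $(1+\epsilon)m/(m-d_r)$ of that of the best rank-$r$ approximation.
\end{itemize}

\subsection{Prior literature}

The theory starts with Recht, Fazel and Parrilo \cite{RFP}, whose logarithmic factor was removed in \cite{CP}. Later work found sharp restricted isometry conditions \cite{CZ}, and oracle inequalities with constant one in front of the bias, though not of the variance \cite{KLT}. Nuclear-norm minimization succeeds with about $3d_r$ Gaussian measurements \cite{CRPW}, and its phase transition is known exactly \cite{DGM,ALMT,DG}. For square matrices of small relative rank the factor $3$ is necessary, so \eqref{eq:intro} requires a different estimator. If computation and noise are ignored, any $m>d_r$ suffices \cite{RSB}.

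The closest work is that of Romanov and Gavish \cite{RG}. They combine approximate message passing (AMP) with a nonconvex singular value shrinker, and find in experiments a phase transition close to $d_r$. They rely on the principle that the phase transition and noise sensitivity of AMP are determined by the worst-case risk of its denoiser \cite{DMM,DJM,MMB}. We follow the same principle. For a random $M$ with a known prior, the Bayes error and message passing algorithms were studied by methods of statistical physics in \cite{SSZ,Erba}, and the Bayes error at proportional rank was established rigorously in \cite{XMZK}. We know of no earlier proof that an efficient method reaches $d_r$ for every matrix of rank $r$.

Two ingredients are needed. The first is a denoiser whose worst-case risk is $d_r$. This was known in the limit of fixed rank \cite{GD14,GD17}. At proportional rank, Donoho and Gavish \cite{DG} proved the lower bound and left a gap of up to a factor $3$. The second is an analysis of the iteration. State evolution for general denoisers \cite{BMN} treats a fixed number of steps with $m$ proportional to $np$, and the non-asymptotic theory of \cite{LW} is developed for sparse and robust regression. We need to allow $m\ll np$ and a growing number of steps, and we design an iteration in which errors do not accumulate.

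\subsection{Problem setup}

Throughout, $M$ is a fixed matrix and $[\cA(X)]_i=\langle A_i,X\rangle$, where $A_1,\dots,A_m$ have independent $\mathcal N(0,1/m)$ entries. The noise $z$ is independent of $\cA$ and has i.i.d.\ $\mathcal N(0,\sigma^2)$ entries, with $\sigma\ge0$. This is the setting of \eqref{eq:CP}.

\subsection{Algorithms}\label{sec:alg}

The estimator has three layers. Its parameters $\alpha,\gamma_0,\gamma_1,\kappa,c_0,c_1$ are small positive constants which depend only on $\epsilon$ and are fixed in Section \ref{sec:proofs}.

\paragraph{Two denoisers.}
Put $\beta=p/n$. Write the SVD of $Y\in\R^{p\times n}$ as $Y=\sqrt n\sum_ix_iu_iv_i^*$ with $x_1\ge\dots\ge x_p$. For an odd function $f$, set $f[Y]=\sqrt n\sum_if(x_i)u_iv_i^*$. Let
\[
\phi(x)=\sqrt{x^2-2(1+\beta)+(1-\beta)^2/x^2}\quad\text{for }x\ge1+\sqrt\beta,
\]
and $\phi=0$ on $[0,1+\sqrt\beta]$. This is the optimal shrinker for fixed rank \cite{SN,GD17}. The first denoiser is
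\[
\eta_0(Y)=f[Y],\qquad f(x)=(\phi(x)-\gamma_0)_+\quad(x\ge0).
\]
For the second, let $\nu=\frac1{2n}\sum_i(\delta_{x_i}+\delta_{-x_i})$, a measure of mass $\beta$, and set
\begin{equation}\label{eq:eta1}
\eta_1(Y)=Y-g_\nu[Y],\qquad
g_\nu(x)=2\int\frac{x-w}{(x-w)^2+4\kappa^2}\,d\nu(w)+\frac{(1-\beta)x}{\max(x^2,\gamma_1^2)} .
\end{equation}
This is a regularized form of an estimator of Stein \cite{Stein}, and of the rotationally invariant estimators of \cite{BABP,Troiani}.

\paragraph{One pass.}
Split the measurements into two batches, of sizes $m_2=\lceil\alpha m\rceil$ and $m_1=m-m_2$. Let $\cA_i$ and $y^{(i)}$ be the operator and the data of batch $i$, both multiplied by $\sqrt{m/m_i}$. A pass starts from a matrix $X_0$ and keeps a list $W_1,W_2,\dots$ of search directions, initially empty. Let $T=\lfloor c_0n\rfloor$. For $t=0,1,\dots,T$, do the following.
\begin{enumerate}
\item Let $\cK_t$ be the span of the list. Let $X_t$ minimize $\|y^{(2)}-\cA_2(X)\|$ over $X\in X_0+\cK_t$, and put $v_t=y^{(2)}-\cA_2(X_t)$. If $t=T$ or $v_t=0$, stop and return $(X_t,\|v_t\|)$.
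\item For $i=1,2$, apply Gram--Schmidt to $y^{(i)}-\cA_i(X_0),\cA_i(W_1),\cA_i(W_2),\dots$, and let $Q_i$ have the resulting orthonormal vectors as columns. (If the vectors are dependent, stop as in Step 1.) Set
\[
Y_t=X_t+\cA_1^*(Q_1Q_2^*v_t).
\]
Let $\tau_t$ be $\|v_t\|/\sqrt{m_1}$ rounded up to an integer power of $1+1/n$.
\item For $j=0,1$, append $\tau_t\eta_j(Y_t/\tau_t)-X_0$ to the list, unless it is already in the span of the list.
\end{enumerate}
The map $Q_1Q_2^*$ carries the residual from the small batch to the large one. It plays the role of the Onsager correction in AMP: we shall see that $Y_t$ behaves like $M$ plus white noise of level $\tau_t$.

\paragraph{Restarts.}
Fix an integer $J\ge1$, the number of bits of precision, and put $\omega=e^{-c_1n/8}$. If $y=0$, output zero. Otherwise draw $U$ uniformly from $[0,1]^{p\times n}$, and define the entrywise rounding $[X]_\ell=\ell\lfloor X/\ell+U\rfloor$. Start with $M^{(0)}=0$ and $\hat D_0=\|y\|$. For $j=1,\dots,J$, let $\ell_j$ be the smallest integer power of $2$ with
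\[
\ell_j\ge2\omega^{-1}\max(\hat D_{j-1},2^{-j}\|y\|),
\]
and let $(M^{(j)},\hat D_j)$ be the output of a pass started from $[M^{(j-1)}]_{\ell_j}$. All passes use the same data. The estimate is
\begin{equation}\label{eq:est}
\hat M=\begin{cases}M^{(J)}&\text{if }\fro{M^{(J)}}^2>\sqrt\alpha\,n\hat D_J^2/m,\\0&\text{otherwise.}\end{cases}
\end{equation}
In all there are $O(Jn)$ steps. Each consists of one SVD and linear algebra of size polynomial in $m$ and $n$.

\subsection{Organization of the paper}

Section \ref{sec:den} treats denoising. Section \ref{sec:mm} identifies the minimax error for matrices of rank $r$. The main theorem is in Section \ref{sec:oracle}, and Section \ref{sec:full} compares it with \eqref{eq:CP}. The proofs are in Section \ref{sec:proofs}, and Section \ref{sec:disc} discusses limitations.

\subsection{Notation}

The singular values of $X$ are $\sigma_1(X)\ge\sigma_2(X)\ge\cdots$. We write $\fro{\cdot}$ for the Frobenius norm, and $\|\cdot\|$ for the operator norm of a matrix or the Euclidean norm of a vector. For $0\le r\le p$, $M_r$ is a best rank-$r$ approximation of $M$, and
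\[
b_r=\fro{M-M_r}^2=\sum_{i>r}\sigma_i^2(M),\qquad d_r=r(n+p-r)\ge nr .
\]
A standard Gaussian vector or matrix has i.i.d.\ $\mathcal N(0,1)$ entries, and $G$ is a standard Gaussian $p\times n$ matrix. The constant $C$ may change from line to line.

\section{Main Results}

\subsection{Matrix denoising}\label{sec:den}

Our basic tool concerns the case in which every entry of $M$ is observed.

\begin{theorem}\label{thm:den}
For each $\alpha\in(0,1)$ there are $\gamma_0,\gamma_1,\kappa,\rho>0$, $L\ge1$ and $n_0$ with the following property. For $n\ge n_0$ and $p\le n$, the maps $\eta_0,\eta_1$ are $L$-Lipschitz in the Frobenius norm, and for every $M$ and every $0\le r\le p$,
\begin{equation}\label{eq:den}
\E\fro{\eta_j(M+G)-M}^2\le(1+\alpha)(b_r+d_r)+\alpha n,
\end{equation}
where $j=0$ if $b_r+d_r+n\le\rho np$ and $j=1$ otherwise.
\end{theorem}

If $\rank(M)\le r$, then $b_r=0$ and the choice of $j$ does not depend on $M$. On the other hand, \cite[Theorem 9]{DG} states that every denoiser has worst-case risk at least $d_r-r$ over such matrices. Since $r\le d_r/n$, we obtain the following.

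\begin{corollary}\label{cor:den}
As $n\to\infty$, uniformly over $1\le r\le p\le n$,
\[
\inf_\eta\ \sup_{\rank(M)\le r}\E\fro{\eta(M+G)-M}^2=(1+o(1))\,d_r .
\]
\end{corollary}

For square matrices of small relative rank, the minimax risk of singular value soft thresholding is asymptotic to $6nr$ \cite{DG}. Soft thresholding is therefore suboptimal by exactly a factor $3$ in this limit, as conjectured there.

\subsection{The estimator is asymptotically minimax}\label{sec:mm}

We return to the recovery problem, and begin with matrices of exactly low rank.

\begin{theorem}\label{thm:low}
For each $\epsilon\in(0,1/2)$ there are $c>0$ and $n_0$ such that the following holds for $n\ge n_0$. Let $1\le r\le p$, $\rank(M)\le r$ and $d_r/(1-\epsilon)\le m\le e^{cn}$. Then with probability at least $1-Je^{-cn}$, the estimate \eqref{eq:est} obeys
\[
\fro{\hat M-M}^2\le(1+\epsilon)\frac{d_r\sigma^2}{1-d_r/m}+4^{-J}\fro M^2 .
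\]
\end{theorem}

Nothing is assumed about the condition number of $M$. The first term cannot be improved, even if $r$ and $\sigma$ are known.

\begin{theorem}\label{thm:lower}
Let $\epsilon\in(0,1/2)$, $n\ge n_0(\epsilon)$, $\sigma>0$, $1\le r\le p$ and $d_r\le(1-\epsilon)m$. For every estimator $\tilde M$ there is a matrix $M$ of rank $r$, with $\fro M\le n^6\sigma$, such that with probability at least $1-\epsilon$,
\[
\fro{\tilde M-M}^2\ge(1-\epsilon)\frac{d_r\sigma^2}{1-d_r/m}.
\]
\end{theorem}

For these matrices the term $4^{-J}\fro M^2$ is negligible once $J$ is a large multiple of $\log n$. The two theorems thus determine the minimax error, including its blow-up as $m$ approaches $d_r$.

\subsection{Oracle inequalities}\label{sec:oracle}

The oracle of \cite{CP} reveals a column space, which leaves $nr$ unknowns. By Theorem \ref{thm:lower}, it cannot in general be matched with constant one. Consider instead an oracle which reveals the tangent space
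\[
\mathcal T_r=\{U_rX^*+X'V_r^*:\ X\in\R^{n\times r},\ X'\in\R^{p\times r}\},
\]
where $U_r,V_r$ hold the top $r$ singular vectors of $M$, and suppose we fit $y$ by least squares over $\mathcal T_r$. This space has dimension $d_r$, contains $M_r$ and is orthogonal to $M-M_r$. Hence $\cA(M-M_r)+z$ is white noise of variance $\sigma^2+b_r/m$, independent of the restriction of $\cA$ to $\mathcal T_r$. For $m>d_r+1$, the formula for the mean of an inverse Wishart matrix gives the risk
\[
b_r+\frac{md_r}{m-d_r-1}\Bigl(\sigma^2+\frac{b_r}m\Bigr)\ \ge\ \frac{b_r+d_r\sigma^2}{1-d_r/m}.
\]
We let the oracle choose the rank as well, and define
\begin{equation}\label{eq:R}
\cR=\min\Bigl\{\frac{b_r+d_r\sigma^2}{1-d_r/m}:\ 0\le r\le p,\ d_r\le(1-\epsilon)m\Bigr\}.
\end{equation}
Separating $r=0$ from $r\ge1$ shows that
\begin{equation}\label{eq:Rbounds}
\min(\fro M^2,n\sigma^2)\le\cR\le\fro M^2 .
\end{equation}
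Here is our main result. It contains Theorem \ref{thm:low}.

\begin{theorem}\label{thm:main}
For each $\epsilon\in(0,1/2)$ there are $c>0$, $n_0$ and a choice of the parameters in Section \ref{sec:alg} such that the following holds. Let $n\ge n_0$, $p\le n$, $n\le m\le e^{cn}$ and $J\ge1$. For every fixed $M\in\R^{p\times n}$ and $\sigma\ge0$, with probability at least $1-Je^{-cn}$,
\begin{equation}\label{eq:main}
\fro{\hat M-M}^2\le(1+\epsilon)\,\cR+4^{-J}\fro M^2 .
\end{equation}
\end{theorem}

If $\sigma>0$, then by \eqref{eq:Rbounds} the last term is at most $\epsilon\cR$ once $J$ is of order $\log(1/\epsilon)+\log(2+\fro M/\sigma)$.

\subsection{Full-rank matrices}\label{sec:full}

Theorem \ref{thm:main} places no condition on the rank of $M$. To put it in the form \eqref{eq:CP}, take $r$ in \eqref{eq:R} to be the number of $i\le\bar r$ with $\sigma_i^2(M)>(n+p)\sigma^2$.

\begin{corollary}
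On the event \eqref{eq:main}, for every $\bar r\le p$ with $d_{\bar r}\le(1-\epsilon)m$,
\[
\fro{\hat M-M}^2\le\frac{1+\epsilon}{1-d_{\bar r}/m}\Bigl(\sum_{i\le\bar r}\min\bigl(\sigma_i^2(M),(n+p)\sigma^2\bigr)+\sum_{i>\bar r}\sigma_i^2(M)\Bigr)+4^{-J}\fro M^2 .
\]
\end{corollary}

The recovered part of $M$ may now have $(1-\epsilon)m$ degrees of freedom, and the hypothesis $m\le c_0n^2/\log(m/n)$ of \eqref{eq:CP} is relaxed to $m\le e^{cn}$.

\section{Proofs}\label{sec:proofs}

We use four groups of standard facts.

\emph{Concentration} \cite{DS,Ver}. If $\Psi$ is $L$-Lipschitz and $g$ is standard Gaussian, then $\P(\Psi(g)>\E\Psi(g)+Lt)\le e^{-t^2/2}$. Moreover, $\sqrt n-\sqrt p\le\E\sigma_p(G)\le\E\|G\|\le\sqrt n+\sqrt p$.

\emph{Perturbation.} Weyl's inequality gives $\sigma_{i+r}(Y+X)\le\sigma_i(Y)$ when $\rank(X)\le r$. Mirsky's gives $\sum_i(\sigma_i(Y)-\sigma_i(Y'))^2\le\fro{Y-Y'}^2$. If $f$ is odd and $L$-Lipschitz, then so is $Y\mapsto f[Y]$. To see this, apply the identity $\fro{f(S)-f(S')}^2=\sum_{i,j}(f(s_i)-f(s_j'))^2\langle w_i,w_j'\rangle^2$, valid for symmetric matrices with eigenpairs $(s_i,w_i)$ and $(s_j',w_j')$, to the symmetric dilations of $Y/\sqrt n$ and $Y'/\sqrt n$.

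\emph{Stein's identity.} For Lipschitz $\eta$, we have $\E\langle G,\eta(M+G)\rangle=\E\dv\eta(M+G)$. If $\eta(Y)=\sqrt n\sum_ia_i(x)u_iv_i^*$, then almost everywhere \cite{Stein,CST}
\begin{equation}\label{eq:div}
\dv\eta=\sum_i\frac{\partial a_i}{\partial x_i}+(n-p)\sum_i\frac{a_i}{x_i}+\sum_{i\ne j}\frac{x_ia_i-x_ja_j}{x_i^2-x_j^2}.
\end{equation}
Here $a_i$ may depend on all the singular values, since $\partial a_i/\partial x_j$ with $j\neq i$ lies off the diagonal of the Jacobian in the basis $\{u_iv_j^*\}$. The summand in the last sum equals $\frac12\bigl(\frac{a_i-a_j}{x_i-x_j}+\frac{a_i+a_j}{x_i+x_j}\bigr)$.

\emph{The Marchenko--Pastur law} \cite{BS}. Let $\mu_\beta$ be the limiting law of the singular values of $G/\sqrt n$ at aspect ratio $\beta$. It is supported in $[0,1+\sqrt\beta]$, and the formula for its Stieltjes transform reads
\begin{equation}\label{eq:MP}
2\beta\int\frac{x}{x^2-w^2}\,d\mu_\beta(w)=x-\frac{1-\beta}x-\phi(x),\qquad x>1+\sqrt\beta .
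\end{equation}
Let $\Delta$ be the supremum of $|\frac1n\sum_i\psi(\sigma_i(G)/\sqrt n)-\beta\int\psi\,d\mu_\beta|$ over $1$-Lipschitz $\psi$ with $|\psi|\le1$. Then $\max_{p\le n}\E\Delta^2\to0$ as $n\to\infty$. Indeed, along a subsequence on which $\beta$ has a positive limit this is the Marchenko--Pastur theorem, and if $\beta\to0$ it follows from $\Delta\le2\beta$.

\subsection{Proof of Theorem \ref{thm:den}}

Let $Y=M+G$. For both denoisers, the exact constant comes from the following bound.

\begin{lemma}\label{lem:tail}
For $0\le r\le p$, we have $\E\sum_{i>r}\sigma_i^2(Y)\le b_r+(n-r)(p-r)$.
\end{lemma}

\begin{proof}
After a rotation, the last $p-r$ rows of $M$ form a matrix $M'$ with $\fro{M'}^2=b_r$. Let $G'$ be the corresponding rows of $G$. Let $P$ project onto the orthogonal complement of the first $r$ rows of $Y$. Then $P$ has rank $n-r$ and is independent of $G'$. Since $Y-YP$ has rank at most $r$,
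\[
\E\sum_{i>r}\sigma_i^2(Y)\le\E\fro{YP}^2=\E\fro{(M'+G')P}^2\le b_r+(p-r)(n-r).\qedhere
\]
\end{proof}

We first treat matrices of low complexity.

\begin{lemma}\label{lem:eta0}
Let $\gamma_0,\rho\in(0,1)$. The map $\eta_0$ is $3/\gamma_0$-Lipschitz. If $R:=b_r+d_r+n\le\rho np$, then
\[
\E\fro{\eta_0(Y)-M}^2\le b_r+d_r+\bigl(\gamma_0^2+C\sqrt\rho+C(\E\Delta^2)^{1/2}\bigr)R,
\]
where $C$ depends only on $\gamma_0$.
\end{lemma}

\begin{proof}
Put $x_*=1+\sqrt\beta$. Since $x_*^2\le2(1+\beta)$,
\begin{equation}\label{eq:phi}
\phi(x)^2\ge x^2-2(1+\beta)\quad\text{for all }x\ge0 .
\end{equation}
For $x\ge x_*$ we have $0\le(\phi^2)'\le2x$. Hence $0\le f(x)\le x$, and $f(x)>0$ implies $x^2>x_*^2+\gamma_0^2$. Where $f>0$ we also have $0\le f'\le x/\phi\le(1+4/\gamma_0^2)^{1/2}\le3/\gamma_0$. This proves the Lipschitz bound.

Let $\bar x=(x_*^2+\gamma_0^2/2)^{1/2}$, and let $k$ be the number of $x_i$ exceeding $\bar x$. Let $x_i'$ be the singular values of $(G+M-M_r)/\sqrt n$, so that $x_{i+r}\le x_i'$. By Mirsky's inequality,
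\[
(k-r)(\bar x-x_*)^2\le\sum_i(x_i'-x_*)_+^2\le 2b_r/n+2\bigl(\|G\|-\sqrt n-\sqrt p\bigr)_+^2 .
\]
Each of $r$, $b_r/n$ and $1$ is at most $R/n$, so concentration gives
\begin{equation}\label{eq:k}
\E k^2\le C(R/n)^2\le C\rho R .
\end{equation}

Now use \eqref{eq:div} with $a_i=f(x_i)$. The first sum and the pairs with $i,j\le k$ contribute at most $Ck^2$. Pairs with $i,j>k$ contribute nothing. The remaining pairs contribute at most
\[
2\sum_{i:\,f(x_i)>0}\frac{f(x_i)}{x_i}\sum_{j=1}^p\psi_{x_i}(x_j),\qquad\psi_x(w)=\frac{x^2}{x^2-\min(w,\bar x)^2}.
\]
When $f(x)>0$, the function $\psi_x$ is positive and nondecreasing on $[0,\infty)$, and its supremum and Lipschitz constant are at most $C$, uniformly in $x$. The inequalities of Weyl and Mirsky therefore give
\[
\sum_j\psi_x(x_j)\le Cr+\sum_j\psi_x(x_j')\le Cr+C\sqrt{pb_r/n}+Cn\Delta+p\int\psi_x\,d\mu_\beta .
\]
The first two terms on the right are at most $C\sqrt\rho\,n$. We evaluate the integral by \eqref{eq:MP} and add the middle sum of \eqref{eq:div}, to obtain
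\[
\dv\eta_0(Y)\le n\sum_if(x_i)\bigl(x_i-\phi(x_i)\bigr)+Ck^2+Ckn(\sqrt\rho+\Delta).
\]
By Stein's identity, the risk equals $\fro M^2+\E[\fro{\eta_0(Y)}^2-2\langle\eta_0(Y),Y\rangle+2\dv\eta_0(Y)]$. Since $2f\phi-f^2=(\phi^2-\gamma_0^2)_+$, \eqref{eq:k} and Cauchy--Schwarz bound it by
\begin{equation}\label{eq:risk0}
\fro M^2-n\E\sum_i\bigl(\phi(x_i)^2-\gamma_0^2\bigr)_++C\bigl(\sqrt\rho+(\E\Delta^2)^{1/2}\bigr)R .
\end{equation}
Keep only the terms $i\le r$ and apply \eqref{eq:phi}. As $\E\fro Y^2=\fro M^2+np$, Lemma \ref{lem:tail} says that $\E\sum_{i\le r}\sigma_i^2(Y)\ge\fro M^2-b_r+d_r$. So the first two terms of \eqref{eq:risk0} are together at most
\[
b_r-d_r+2r(n+p)+\gamma_0^2nr=b_r+d_r+2r^2+\gamma_0^2nr .
\]
Finally, $r^2\le(R/n)^2\le\rho R$ and $nr\le R$.
\end{proof}

The analysis of $\eta_1$ rests on a deterministic inequality. Put $\lambda=1-\beta$. Write $\partial g(x,w)=\frac{g(x)-g(w)}{x-w}$, with $\partial g(x,x)=g'(x)$, and define
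\[
\Phi=2\iint\partial g_\nu\,d\nu\,d\nu+2\lambda\int\frac{g_\nu(x)}x\,d\nu-\int g_\nu^2\,d\nu .
\]

\begin{lemma}\label{lem:det}
For each $\gamma_1\in(0,1/4)$ there is $\kappa>0$ such that, for all $0\le r\le p\le n$ and all positive $x_1,\dots,x_p$ different from $\gamma_1$,
\[
\Phi\ge\frac{2(p-r)(n-r)}{n^2}-\frac1n\sum_{i>r}x_i^2-5\gamma_1\beta .
\]
\end{lemma}

\begin{proof}
Let $g_1,g_2$ be the two terms of $g_\nu$ in \eqref{eq:eta1}. Then $\Phi=\Phi_1+\Phi_2+\Phi_3+\Phi_4$, where, with all integrals taken against $\nu$,
\begin{align*}
\Phi_1&=2\iint\partial g_1-\int g_1^2,&\Phi_2&=2\lambda\int\frac{g_2}x-\int g_2^2,\\
\Phi_3&=2\lambda\int\frac{g_1}x,&\Phi_4&=2\iint\partial g_2-2\int g_1g_2 .
\end{align*}
Let $P_\kappa(x)=\kappa/(\pi(x^2+\kappa^2))$ be the Poisson kernel. Set
\[
q=P_\kappa*\nu,\qquad I=\frac{4\pi^2}3\int q^3\,dx,\qquad V(x)=\frac{\lambda^2}{\max(x^2,\gamma_1^2)} .
\]
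Up to normalization, $I$ is Voiculescu's free Fisher information of $q$ \cite{Voi}.

\emph{The term $\Phi_1$.} Let $F(\zeta)=\int(\zeta-w)^{-1}d\nu(w)$, and write $F(x+i\kappa)=H(x)-i\pi q(x)$. Cauchy's theorem gives $\int F(x+i\kappa)^3dx=0$, and the imaginary part of this identity is $4\int H^2q\,dx=I$. The functions $F$ and $F^2$ are bounded and analytic on $\operatorname{Im}\zeta\ge\kappa$, so the Poisson formula applies to both. First, $g_1=2\operatorname{Re}F(\cdot+2i\kappa)=2P_\kappa*H$, and Jensen's inequality gives $\int g_1^2\,d\nu\le4\int H^2q\,dx=I$. Second,
\[
\partial g_1(x,x')=-2\operatorname{Re}\int\frac{d\nu(w)}{(x+2i\kappa-w)(x'+2i\kappa-w)},
\]
and therefore
\[
\iint\partial g_1\,d\nu\,d\nu=-2\int\operatorname{Re}\bigl[F(w+2i\kappa)^2\bigr]d\nu(w)=2\int(\pi^2q^2-H^2)\,q\,dx=I .
\]
Thus $\Phi_1\ge I$.

\emph{The other terms.} We have $\lambda g_2/x=V$ and $g_2^2\le V$, so $\Phi_2\ge\int V\,d\nu$. For any function $\varphi$, symmetrizing in $x$ and $w$ gives
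\[
\int g_1\varphi\,d\nu=\iint\partial\varphi(x,w)\bigl(1-2\pi\kappa P_{2\kappa}(x-w)\bigr)\,d\nu(x)\,d\nu(w).
\]
Take $\varphi=1/x$, for which $\partial\varphi=-1/(xw)$. Since $\int x^{-1}d\nu=0$ and $P_{2\kappa}$ is a positive definite kernel, $\Phi_3\ge0$. Next take $\varphi=g_2$, for which $|\partial\varphi|\le\gamma_1^{-2}$, and put $\theta=4\pi\kappa/\gamma_1^2$. Using $P_{2\kappa}=P_\kappa*P_\kappa$ and $q^2\le q^3+q$,
\[
\Phi_4\ge-\theta\iint P_{2\kappa}(x-w)\,d\nu\,d\nu=-\theta\int q^2dx\ge-\theta(I+\beta).
\]
Altogether,
\begin{equation}\label{eq:Phi}
\Phi\ge(1-\theta)I+\int V\,d\nu-\theta\beta .
\end{equation}

\emph{A test function.} Let $a=(p-r)/n$ and $\psi(x)=(4a+2\lambda-x^2-V(x))_+$. Then $0\le\psi\le4$, and the Lipschitz constant of $\psi$ is bounded in terms of $\gamma_1$ alone. We may therefore choose $\kappa$, depending only on $\gamma_1$, so that $5\theta+\sup|P_\kappa*\psi-\psi|\le\gamma_1$. Minimizing over $q\ge0$ shows that $\frac{4\pi^2}3q^3\ge\psi q-\frac1{3\pi}\psi^{3/2}$. Insert this into \eqref{eq:Phi}, and use $\int\psi q\,dx=\int P_\kappa*\psi\,d\nu\le4\beta$. This gives
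\begin{equation}\label{eq:Phi2}
\Phi\ge\int(\psi+V)\,d\nu-\frac1{3\pi}\int\psi^{3/2}dx-\gamma_1\beta .
\end{equation}
Since $\psi+V\ge(4a+2\lambda-x^2)_+$, keeping only the atoms with $i>r$ yields
\[
\int(\psi+V)\,d\nu\ge4a^2+2a\lambda-\frac1n\sum_{i>r}x_i^2 .
\]
For $|x|\ge\gamma_1$ we have $\psi(x)=(4a-(x-\lambda/x)^2)_+$. The map $x\mapsto x-\lambda/x$ preserves Lebesgue measure, because for $\lambda>0$ the two preimages of $u$ increase with $u$ and sum to $u$. Hence
\[
\int_{|x|\ge\gamma_1}\psi^{3/2}dx\le\int(4a-u^2)_+^{3/2}du=6\pi a^2 .
\]
On $|x|<\gamma_1$ the function $\psi$ vanishes unless $\lambda<2\gamma_1$. In that case $\beta>1/2$, and this interval contributes at most $16\gamma_1\le32\gamma_1\beta$. So \eqref{eq:Phi2} gives $\Phi\ge2a(a+\lambda)-\frac1n\sum_{i>r}x_i^2-5\gamma_1\beta$. As $a+\lambda=(n-r)/n$, this is the claim.
\end{proof}

We can now prove Theorem \ref{thm:den}. Let $C$ depend only on $\gamma_1$ and $\kappa$. The function $g_\nu$ is odd and $C$-Lipschitz. If $\nu'$ comes from another matrix $Y'$, then Mirsky's inequality gives
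\[
\sup|g_\nu-g_{\nu'}|\le\frac Cn\sum_i|x_i-x_i'|\le \frac Cn\fro{Y-Y'} .
\]
Thus $\fro{g_\nu[Y']-g_{\nu'}[Y']}\le C\fro{Y-Y'}$, and $\eta_1$ is $C$-Lipschitz.

Apply \eqref{eq:div} with $a_i=g_\nu(x_i)$. The first sum is at most $Cp$ in absolute value. The second equals $n^2\lambda\int g_\nu/x\,d\nu$. The third differs from $n^2\iint\partial g_\nu\,d\nu\,d\nu$ only by the terms $i=j$, whose total is at most $Cp$ in absolute value. Also $\fro{g_\nu[Y]}^2=n^2\int g_\nu^2\,d\nu$. Stein's identity and Lemmas \ref{lem:det} and \ref{lem:tail} now give
\begin{align*}
\E\fro{\eta_1(Y)-M}^2&\le np-n^2\E\Phi+Cp\\
&\le np-(p-r)(n-r)+b_r+5\gamma_1np+Cp\\
&=b_r+d_r+5\gamma_1np+Cp .
\end{align*}
Choose $\gamma_0^2=\alpha/3$. Then choose $\rho$ so that $C\sqrt\rho\le\alpha/3$ in Lemma \ref{lem:eta0}, and set $\gamma_1=\alpha\rho/6$. For large $n$, the risk is at most $b_r+d_r+\alpha R$, for $\eta_0$ when $R\le\rho np$ and for $\eta_1$ otherwise. This is \eqref{eq:den}.\qed

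\subsection{Analysis of one pass}\label{sec:pass}

From here on $C$ is a numerical constant. The first lemma uses the Gaussian conditioning technique of Bolthausen \cite{Bol} and Bayati and Montanari \cite{BM}. Orthogonalized versions of that technique appear in \cite{MW,LW}.

\begin{lemma}\label{lem:cond}
Let $B_1,B_2$ be independent standard Gaussian matrices with $m_1\ge m_2$ rows and $d$ columns, and let $N\le\min(m_2,d)$. Let $E=[e_1,\dots,e_N]$ be random with orthonormal columns. Let $Q_1=[f_1,\dots,f_N]$ and $Q_2$ be obtained from $B_1E$ and $B_2E$ by Gram--Schmidt. Assume that each $e_s$ is a function of $(B_1e_i,B_2e_i,B_1^*f_i)_{i<s}$. Then, on an enlarged probability space,
\begin{equation}\label{eq:cond}
B_1^*Q_1=\Gamma+\sqrt{m_1}\,ES_1,\qquad B_2E=\sqrt{m_2}\,Q_2S_2,
\end{equation}
where $\Gamma$ is a standard Gaussian $d\times N$ matrix and $S_1,S_2$ are upper triangular. With probability at least $1-6e^{-N}$, both obey $\|S_i-I\|\le8\sqrt{N/m_2}$.
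\end{lemma}

\begin{proof}
Reveal the triples $(B_1e_s,B_2e_s,B_1^*f_s)$ in order. Let $P_s$ and $P_s'$ project onto the orthogonal complements of $\{e_1,\dots,e_s\}$ and $\{f_1,\dots,f_s\}$. Suppose that, given the first $s-1$ triples, $P_{s-1}'B_1P_{s-1}$ and $B_2P_{s-1}$ are independent and standard Gaussian on the corresponding subspaces. This is true for $s=1$.

The vector $e_s$ is known at this point, and so are the numbers $\langle f_i,B_1e_s\rangle=\langle B_1^*f_i,e_s\rangle$ for $i<s$. Revealing $B_1e_s$ and $B_2e_s$ thus exposes one column of each Gaussian block. Hence $B_2e_s$ is standard Gaussian, and $P_{s-1}'B_1e_s=\chi_sf_s$, where $\chi_s$ is a chi variable with $m_1-s+1$ degrees of freedom. Since $f_s\perp B_1e_i$ for $i<s$,
\[
B_1^*f_s=\chi_se_s+P_sB_1^*f_s .
\]
The last term is one row of the unexposed block $P'_{s-1}B_1P_s$. It is conditionally standard Gaussian on the range of $P_s$, and once it is revealed the hypothesis holds for $s+1$.

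Let $\Omega$ be upper triangular with i.i.d.\ $\mathcal N(0,1)$ entries, independent of everything else. The vector $P_sB_1^*f_s+\sum_{i\le s}\Omega_{is}e_i$ is standard Gaussian in $\R^d$, given the earlier triples and the earlier columns of $\Omega$. These vectors are therefore independent, and we take them as the columns of $\Gamma$. This proves the first identity, with $\sqrt{m_1}S_1=\operatorname{diag}(\chi_s)-\Omega$. The matrix $B_2E$ is standard Gaussian, and the second identity is its QR decomposition. By Bartlett's theorem, $\sqrt{m_2}S_2$ has chi variables with $m_2-s+1$ degrees of freedom on the diagonal, and i.i.d.\ $\mathcal N(0,1)$ entries above it.

Each chi variable is within $1+3\sqrt N$ of $\sqrt{m_i}$, except with probability $2e^{-2N}$. A triangular Gaussian matrix is a conditional expectation of a full one, so its expected norm is at most $2\sqrt N$. Its norm exceeds $4\sqrt N$ with probability at most $e^{-2N}$. The total failure probability is at most $(4N+2)e^{-2N}\le6e^{-N}$.
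\end{proof}

The next lemma lets us choose a combination of the columns of $\Gamma$ after seeing them. The increment bound in its proof is due to Schechtman \cite{Sch}.

\begin{lemma}\label{lem:unif}
Let $\Gamma\in\R^{d\times N}$ and $g\in\R^d$ be standard Gaussian, and let $\Psi$ be $L$-Lipschitz. With probability at least $1-e^{-N}$,
\[
\sup_{\|u\|=1}\Psi(\Gamma u)\le\E\Psi(g)+CL\sqrt N .
\]
\end{lemma}

\begin{proof}
For distinct unit vectors $u,u'$, the vectors $\Gamma(u+u')$ and $\Gamma(u-u')$ are independent. Given the first, $\Psi(\Gamma u)-\Psi(\Gamma u')$ is an odd, $L\|u-u'\|$-Lipschitz function of the standard Gaussian vector $\Gamma(u-u')/\|u-u'\|$. It is therefore centered and sub-Gaussian with parameter $L\|u-u'\|$. Dudley's inequality \cite{Ver} bounds the expected supremum by $\E\Psi(g)+CL\sqrt N$. The supremum is an $L$-Lipschitz function of $\Gamma$, so concentration finishes the proof.
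\end{proof}

Given $\alpha$, take the denoisers and the constant $L$ of Theorem \ref{thm:den}, and set $c_0=\alpha^3/(200L^2)$. Define
\[
D(X)=\bigl(\fro{X-M}^2+m\sigma^2\bigr)^{1/2}.
\]

\begin{lemma}\label{lem:pass}
Let $\alpha/\epsilon$ be smaller than a suitable numerical constant. There are $c_1>0$ and $n_0$, depending only on $\alpha$ and $\epsilon$, such that the following holds for $m\ge n\ge n_0$. For each fixed $X_0$, with probability at least $1-e^{-c_1n}$, the output $(X,\hat D)$ of the pass obeys $D(X)/2\le\hat D\le2D(X)$ and
\[
\fro{X-M}^2\le(1+\xi)\cR+\xi n\sigma^2+e^{-c_1n}\fro{X_0-M}^2,\qquad\xi=C\alpha/\epsilon .
\]
\end{lemma}

\begin{proof}
Fix an $r$ attaining the minimum in \eqref{eq:R}. Write $\cE_t=\fro{X_t-M}^2$ and $D_t=D(X_t)$. We may assume $D_0>0$, since otherwise the pass returns $M$ at once.

\emph{The noise as an extra coordinate.} Write $z=\sigma z'$ with $z'$ standard Gaussian. We work in $\R^{p\times n}\oplus\R$, identify a matrix $W$ with $(W,0)$, and let $\Pi$ be the projection onto the matrix part. Let $B_i$ have the rows $(\sqrt mA_l,z_l')$ for $l$ in batch $i$, and put $h(X)=(M-X,\sqrt m\sigma)$. Then $B_1,B_2$ are independent and standard Gaussian, $\|h(X)\|=D(X)$, and
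\[
y^{(i)}-\cA_i(X)=m_i^{-1/2}B_ih(X),\qquad\cA_i(W)=m_i^{-1/2}B_iW,\qquad\cA_1^*=m_1^{-1/2}\Pi B_1^* .
\]
Apply Gram--Schmidt to $h(X_0),W_1,W_2,\dots$, discarding dependent vectors, to get $e_1,e_2,\dots$. When the pass ends, continue with a fixed basis until there are $N=2T+1$ vectors.

At step $t$, let $e_1,\dots,e_k$ span $\cK_t+\R h(X_0)$. If $v_t\ne0$, then $h(X_0)\notin\cK_t$, so nothing has been discarded. The matrices in Step 2 are then the Gram--Schmidt orthonormalizations of $B_i[e_1,\dots,e_k]$. Thus the new search directions are functions of $(B_1e_s,B_2e_s,B_1^*f_s)_{s\le k}$, and Lemma \ref{lem:cond} applies. In particular $B_iE$ has full column rank almost surely, so the pass does not stop in Step 2. For large $n$ we have $N\le\alpha^3n/(64L^2)$, and hence
\begin{equation}\label{eq:zeta}
\zeta:=8\sqrt{N/m_2}\le\frac\alpha L\sqrt{n/m}\le\alpha .
\end{equation}

\emph{The good event.} Let $\Lambda$ be the set of powers of $1+1/n$ in $[e^{-n}D_0/(4\sqrt m),\,4D_0/\sqrt m]$. It has at most $Cn^2$ elements. For $\tau\in\Lambda$, let $j(\tau)$ be the index given by Theorem \ref{thm:den} for $M/\tau$ and $r$. By that theorem and Lemmas \ref{lem:cond} and \ref{lem:unif}, the following hold outside an event of probability $Cn^2e^{-N}$. We have $\|S_i-I\|\le\zeta$ for $i=1,2$. For all unit vectors $u$ we have $\fro{\Pi\Gamma u}\le2n$. For all unit vectors $u$ and all $\tau\in\Lambda$,
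\begin{equation}\label{eq:good}
\fro{\tau\eta_{j(\tau)}(M/\tau+\Pi\Gamma u)-M}\le\bigl((1+\alpha)(b_r+d_r\tau^2)+\alpha n\tau^2\bigr)^{1/2}+C\alpha\sqrt n\,\tau .
\end{equation}
The rest of the argument is deterministic.

Write $h(X_t)=Ea$, where $a$ is supported on the first $k$ coordinates. By \eqref{eq:cond}, $v_t=Q_2S_2a$, so
\[
(1-\zeta)D_t\le\|v_t\|\le(1+\zeta)D_t .
\]
This proves the claim about $\hat D$. Since $\|v_t\|$ is nonincreasing, it also gives $D_{t'}\le2D_t$ for $t'\ge t$. If the output has $D(X)\le e^{-n}D_0$, then $\fro{X-M}^2\le e^{-2n}\cE_0$ and we are done. Otherwise the pass runs until $t=T$, and each $D_t$ lies in $[e^{-n}D_0/2,2D_0]$. Moreover,
\begin{equation}\label{eq:tau}
D_t^2/(4m)\le\tau_t^2\le(1+C\alpha)D_t^2/m,
\end{equation}
so that $\tau_t\in\Lambda$.

\emph{One step.} As $S_2$ is upper triangular, $S_2a$ is also supported on the first $k$ coordinates. Thus \eqref{eq:cond} gives
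\[
Y_t=X_t+m_1^{-1/2}\Pi B_1^*Q_1S_2a=X_t+\Pi ES_1S_2a+m_1^{-1/2}\Pi\Gamma S_2a .
\]
Here $X_t+\Pi Ea=M$, $\|S_1S_2-I\|\le3\zeta$, and $m_1^{-1/2}\|S_2a\|$ is within $\tau_t/n$ of $\tau_t$. With $u=S_2a/\|S_2a\|$, it follows that
\[
\fro{Y_t-M-\tau_t\Pi\Gamma u}\le3\zeta D_t+2\tau_t\le C\alpha\sqrt n\,\tau_t/L,
\]
where the last step uses \eqref{eq:zeta}, \eqref{eq:tau} and $n\ge n_0$. The denoisers are $L$-Lipschitz, and both denoised matrices belong to $X_0+\cK_{t+1}$. Hence \eqref{eq:good} and the inequality $(x+w)^2\le(1+\alpha)x^2+(1+1/\alpha)w^2$ give
\begin{equation}\label{eq:dist}
\dist(M,X_0+\cK_{t+1})^2\le(1+C\alpha)(b_r+d_r\tau_t^2)+C\alpha n\tau_t^2 .
\end{equation}

Least squares nearly attains this distance. Indeed, for $W\in\cK_{t+1}$ the normal equations say that $\langle B_2h(X_{t+1}),B_2W\rangle=0$. Both $h(X_{t+1})$ and $W$ are in the range of $E$, and $\|S_2^*S_2-I\|\le3\zeta$. So $|\langle M-X_{t+1},W\rangle|\le3\zeta D_{t+1}\fro W$, and by Pythagoras' theorem
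\[
\cE_{t+1}\le\dist(M,X_0+\cK_{t+1})^2+9\zeta^2D_{t+1}^2 .
\]
Combine this with \eqref{eq:zeta}, \eqref{eq:tau}, \eqref{eq:dist} and $D_{t+1}\le2D_t$. We get
\[
\cE_{t+1}\le(1+C\alpha)b_r+\theta\,(\cE_t+m\sigma^2),\qquad\theta=\frac{d_r+C\alpha(d_r+n)}m .
\]

\emph{Iteration.} Since $1-d_r/m\ge\epsilon$ and $n\le m$, we have $1-\theta\ge(1-C\alpha/\epsilon)(1-d_r/m)\ge\epsilon/2$. Therefore
\[
\cE_T\le\frac{(1+C\alpha)(b_r+d_r\sigma^2)+C\alpha n\sigma^2}{1-\theta}+\theta^T\cE_0\le(1+\xi)\cR+\xi n\sigma^2+e^{-\epsilon T/2}\cE_0 .
\]
The lemma follows with $c_1=\epsilon c_0/4$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:low} and \ref{thm:main}}

It suffices to prove Theorem \ref{thm:main}. Take $\alpha$ to be a small numerical multiple of $\epsilon^4$, and take $c_1$ and $\xi$ from Lemma \ref{lem:pass}. We shall choose $c\le c_1/2$.

Lemma \ref{lem:pass} needs a starting point which is independent of the data. The rounding provides one, because an accurate estimate of $M$ rounds to the same point as $M$ itself. This way of reusing randomness goes back to Saks and Zhou \cite{SZ}.

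Put $D_*=D(0)$. The case $D_*=0$ is trivial. Let $\mathcal L$ be the set of powers of $2$ in $[2^{-J}D_*/\omega,\,16D_*/\omega]$, so that $|\mathcal L|\le J+5$. Consider the event that
\begin{itemize}
\item[(i)] $D_*/2\le\|y\|\le2D_*$;
\item[(ii)] for each $\ell\in\mathcal L$, no entry of $M/\ell+U$ is within $\omega$ of an integer;
\item[(iii)] for each $\ell\in\mathcal L$, the conclusion of Lemma \ref{lem:pass} holds for $X_0=[M]_\ell$.
\end{itemize}
The vector $y$ is $\mathcal N(0,D_*^2I/m)$, and $[M]_\ell$ is independent of the data. So this event fails with probability at most $2e^{-m/C}+(J+5)(2n^2\omega+e^{-c_1n})$. This is at most $Je^{-cn}$ for small $c$ and large $n$. Assume from now on that (i)--(iii) hold.

Let $\cE^{(j)}=\fro{M^{(j)}-M}^2$. We show by induction that for $j\ge0$,
\begin{equation}\label{eq:ind1}
D(M^{(j)})\le2D_*,\qquad D(M^{(j)})/2\le\hat D_j\le2D(M^{(j)}),
\end{equation}
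and that for $j\ge1$,
\begin{equation}\label{eq:ind2}
\cE^{(j)}\le(1+2\xi)\cR+2\xi n\sigma^2+\tfrac12\,4^{-j}\fro M^2 .
\end{equation}
For $j=0$, \eqref{eq:ind1} is (i). Suppose the claims hold for $j-1$. Then $\ell_j\in\mathcal L$, and $\fro{M^{(j-1)}-M}\le2\hat D_{j-1}\le\omega\ell_j$. By (ii), pass $j$ starts from $[M]_{\ell_j}$, so (iii) applies to it. Further,
\[
\fro{[M]_{\ell_j}-M}^2\le n^2\ell_j^2\le64n^2\omega^{-2}\bigl(\cE^{(j-1)}+4^{-j}\fro M^2+m\sigma^2\bigr).
\]
For large $n$ we have $64n^2\omega^{-2}e^{-c_1n}\le e^{-c_1n/2}\le1/m$. Hence
\[
\cE^{(j)}\le(1+\xi)\cR+(\xi n+1)\sigma^2+e^{-c_1n/2}\bigl(\cE^{(j-1)}+4^{-j}\fro M^2\bigr).
\]
Insert $\cE^{(0)}=\fro M^2$ if $j=1$, and \eqref{eq:ind2} for $j-1$ otherwise. For large $n$ this gives \eqref{eq:ind2} for $j$. The first part of \eqref{eq:ind1} follows because $\cR\le\fro M^2$ and $n\le m$. The second part is contained in (iii).

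It remains to remove the term $2\xi n\sigma^2$, which is the purpose of the threshold in \eqref{eq:est}. Write $\cE=\cE^{(J)}$. By \eqref{eq:ind1}, the threshold lies between $\sqrt\alpha\,n\sigma^2/4$ and $4\sqrt\alpha(n\sigma^2+\cE)$. There are two cases.

\paragraph{Case 1: the threshold is exceeded.}
By \eqref{eq:ind2},
\[
\sqrt\alpha\,n\sigma^2/4\le2\fro M^2+2\cE\le6\fro M^2+4\xi n\sigma^2 .
\]
Our choice of $\alpha$ ensures $\xi\le\sqrt\alpha/32$, so $\fro M^2\ge\sqrt\alpha\,n\sigma^2/48$. By \eqref{eq:Rbounds}, $\cR$ has the same lower bound. Thus $2\xi n\sigma^2\le C(\sqrt\alpha/\epsilon)\cR$, and \eqref{eq:ind2} implies \eqref{eq:main}.

\paragraph{Case 2: the estimate is set to zero.}
The squared error is $\fro M^2$. If $\fro M^2\le n\sigma^2$, this equals $\cR$ by \eqref{eq:Rbounds}. Otherwise $n\sigma^2\le\cR$. Then $\cE$ and $n\sigma^2$ are both at most $B=(1+4\xi)\cR+\frac124^{-J}\fro M^2$, and
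\[
\fro M\le\sqrt{\cE}+\fro{M^{(J)}}\le(1+3\alpha^{1/4})\sqrt B .
\]
This again implies \eqref{eq:main}.\qed

\subsection{Proof of Theorem \ref{thm:lower}}

As in \cite{CP}, we compare with a Bayes problem on a linear space, but we use the whole tangent space. Take $\sigma=1$ and write $d=d_r\ge n$. All limits are as $n\to\infty$ with $\epsilon$ fixed, and are uniform in $p$, $r$, $m$ and the estimator.

Let $\mathcal T$ be the $d$-dimensional space of matrices whose lower right $(p-r)\times(n-r)$ block vanishes. Let $\Xi\in\mathcal T$ have i.i.d.\ $\mathcal N(0,n)$ entries elsewhere, and set
\[
M'=\begin{bmatrix}n^5I_r+\Xi_{11}&\Xi_{12}\\\Xi_{21}&0\end{bmatrix}.
\]
With probability tending to one, $\fro\Xi^2\le2n^3$. In that case, define $M$ by replacing the zero block with $\Xi_{21}(n^5I_r+\Xi_{11})^{-1}\Xi_{12}$. Then $\rank(M)=r$, $\fro M\le n^6$ and $\fro{M-M'}\le4n^{-2}$. The Kullback--Leibler divergence between the laws of $(\cA,y)$ under $M$ and $M'$ is $\fro{M-M'}^2/2$, so their total variation distance tends to zero. It therefore suffices to show that, with $\Xi$ random and the data generated from $M'$,
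\begin{equation}\label{eq:bayes}
\P\bigl(\fro{\tilde M-M'}^2\le s\bigr)\to0,\qquad s=(1-\epsilon/2)\frac d{1-d/m}.
\end{equation}
Some value of $\Xi$ then supplies the required matrix $M$.

Let $A$ be the $m\times d$ matrix of $\cA$ restricted to $\mathcal T$. Given the data, $\Xi$ is Gaussian with covariance $\Sigma=(A^*A+I/n)^{-1}$. By Anderson's inequality, a ball of given radius has the largest Gaussian measure when it is centered at the mean. So the probability in \eqref{eq:bayes} is at most $\P(g^*\Sigma g\le s)$, where $g$ is an independent standard Gaussian vector.

With probability tending to one, the least singular value of $A$ is at least $\epsilon/4$. Then $\|\Sigma\|\le16/\epsilon^2$ and $\trace\Sigma=(1+o(1))\trace(A^*A)^{-1}$. Each diagonal entry of $(A^*A)^{-1}$ is distributed as $m/\chi^2_{m-d+1}$, which has mean $m/(m-d-1)$ and variance tending to zero. By Chebyshev's inequality, $d^{-1}\trace\Sigma-(1-d/m)^{-1}\to0$ in probability. Given $A$, the variable $g^*\Sigma g/d$ has mean $d^{-1}\trace\Sigma$ and variance at most $2\|\Sigma\|^2/d$. This proves \eqref{eq:bayes}.\qed

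\section{Discussion}\label{sec:disc}

For Gaussian measurements, requiring polynomial time costs nothing to leading order, either in the number of measurements or in the minimax error. The reason is Theorem \ref{thm:den}: the risk of denoising a rank-$r$ matrix is essentially at most $d_r$ times the noise variance, at every signal-to-noise ratio. Each step of the iteration then contracts the squared error by a factor of about $d_r/m$.

The results have some limitations. Like \eqref{eq:CP}, they hold for each fixed $M$. They do not replace the theorems of \cite{CP} which hold for all low-rank matrices at once under the restricted isometry property. Without noise we obtain relative error $2^{-J}$ with failure probability $Je^{-cn}$, rather than exact equality. Running time is counted in arithmetic operations and SVDs. We have not estimated $n_0(\epsilon)$, and the parameters in the proofs are not meant for practical use. Finally, Lemma \ref{lem:cond} depends on Gaussian rotation invariance, and we do not know whether Theorem \ref{thm:main} holds for sub-Gaussian or rank-one measurements.

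\end{document}
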